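\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\newcommand{\sym}{\sum_{\mathrm{sym}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title[Mean square with a Dirichlet polynomial longer than the conductor]{The mean square of a Dirichlet $L$-function times a Dirichlet polynomial longer than the conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent Balasubramanian, Conrey and Heath-Brown \cite{BCH} evaluated the mean square over $[0,T]$ of $\zeta(\frac12+it)$ times an arbitrary Dirichlet polynomial of length $T^\vartheta$ with $\vartheta<1/2$. They conjectured that their formula persists for $\vartheta<1$. The exponent $1/2$ has since been raised to $17/33$ in \cite{BCR}, to $14/27$ in \cite{DRZ} and to $207/389$ in \cite{Pa}. For Dirichlet $L$-functions to a prime modulus it was raised to $51/101$ in \cite{BPRZ}. With a further average over moduli $q\asymp Q$, Conrey, Iwaniec and Soundararajan \cite{CIS} reached every length $Q^\vartheta$ with $\vartheta<1$; see \cite{CKLT} for analogues of higher degree.

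This last family has about $Q^2$ members, so one may ask what happens when the polynomial is longer than the conductor. We answer this question for $\vartheta<4/3$, with arbitrary coefficients and with no average in the $t$-aspect.

We keep the setting of \cite{CIS}. The symbols $*$ and $\flat$ restrict a sum over characters to the primitive and the even primitive ones, and $\phi^*(q)$, $\phi^\flat(q)$ count these. For $\chi$ even and primitive put $\Lambda(\frac12+s,\chi)=(q/\pi)^{s/2}\Gamma(\frac14+\frac s2)L(\frac12+s,\chi)$. Fix a smooth function $W$ supported on $[1,2]$, let $\alpha,\beta\ll1/\log Q$, and set
$$
\Delta(h,k)=\sum_qW\Big(\frac qQ\Big)\sumf_{\chi\bmod q}\Lambda(\tfrac12+\alpha,\chi)\Lambda(\tfrac12+\beta,\overline\chi)\chi(h)\overline\chi(k).
$$
Let $\Gamma_{\alpha,\beta}(s)=\Gamma(\frac14+\frac{\alpha+s}2)\Gamma(\frac14+\frac{\beta+s}2)$ and $\zeta_q(s)=\zeta(s)\prod_{p|q}(1-p^{-s})$. We write $\sym$ for the sum of an expression and its image under $(\alpha,\beta)\mapsto(-\beta,-\alpha)$. The main term of \cite{CIS} is
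$$
\mathcal M(h,k)=\sum_{(q,hk)=1}W\Big(\frac qQ\Big)\phi^\flat(q)\sym\Big(\frac q\pi\Big)^{\frac{\alpha+\beta}2}\Gamma_{\alpha,\beta}(0)\frac{(h,k)^{1+\alpha+\beta}}{h^{\frac12+\beta}k^{\frac12+\alpha}}\zeta_q(1+\alpha+\beta),
$$
understood as a limit if $\alpha+\beta=0$. Throughout, $N=Q^\vartheta$ and $\lambda_h\ll h^\epsilon$ are complex numbers supported on $h\le N$. We abbreviate
$$
\Delta[\lambda]=\sum_{h,k\le N}\frac{\lambda_h\overline{\lambda_k}}{\sqrt{hk}}\Delta(h,k),
$$
and likewise for other functions of $h$ and $k$. The theorem of \cite{CIS} says that $\Delta[\lambda]=\mathcal M[\lambda]+O(Q^{2-(1-\vartheta)/2+\epsilon})$ for $\vartheta<1$. Our first result shows that it is enough for the exponential sums of $\lambda$, rather than its length, to stay below $Q$.

\begin{theorem}\label{thm1}
Fix $0<\vartheta<4/3$ and $\eta>0$. Suppose that
\begin{equation}\label{hyp}
\sum_{h\le x}\lambda_he(h\theta)\ll Q^{1-\eta}
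\end{equation}
uniformly for $x\le N$ and real $\theta$. Then, for some $\delta=\delta(\vartheta,\eta)>0$,
$$
\Delta[\lambda]=\mathcal M[\lambda]+O(Q^{2-\delta}).
$$
\end{theorem}

If $\vartheta<1$ then \eqref{hyp} is automatic. For every $\vartheta<4/3$ it follows from a bound $O(x^{3/4+\epsilon})$. Such a bound holds for the normalized coefficients of a holomorphic Hecke cusp form of level one and of its symmetric square \cite{Mi}, and under GRH for the M\"obius function \cite{BH}. The exponent in \eqref{hyp} cannot be taken larger than $1$.

\begin{theorem}\label{thm2}
Fix $\vartheta>1$, and suppose that $\alpha=\beta=0$ and that $W\ge0$ is not identically zero. For $\lambda_h=h/N$ and large $Q$ we have $\Delta[\lambda]-\mathcal M[\lambda]\gg Q^2(\log Q)^2$.
\end{theorem}

For arbitrary coefficients the main term must therefore change at $\vartheta=1$. We now describe the correct one. Put
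\begin{gather*}
V_{\alpha,\beta}(x)=\frac1{2\pi i}\int_{(1)}\Gamma_{\alpha,\beta}(s)x^{-s}\frac{ds}s,\\
f_{m,n}(x)=W\Big(\frac xQ\Big)\sym\Big(\frac x\pi\Big)^{\frac{\alpha+\beta}2}\frac{V_{\alpha,\beta}(\pi mn/x)}{m^{\frac12+\alpha}n^{\frac12+\beta}}.
\end{gather*}
The approximate functional equation (\cite[Lemma 1]{CIS}, with the optional polynomial factor omitted) gives
\begin{equation}\label{afe}
\Delta(h,k)=\sum_{m,n}\sum_qf_{m,n}(q)\sumf_{\chi\bmod q}\chi(mh)\overline\chi(nk).
\end{equation}
Let $\mathcal D(h,k)$ be the contribution of the diagonal $mh=nk$.

For positive integers $u,v$ we always write $g=(u,v)$, $u=gu_0$, $v=gv_0$ and $\kappa(a)=(a,g)/a$. For $\operatorname{Re}w<1$ define
\begin{equation}\label{Zdef}
\cZ_r(w;u,v)=\zeta_{u_0v_0}(1-w)\frac{r^w}{\phi(r)}\prod_{p|r}\Big(1-\frac{\kappa(p)}{p^w}\Big)\prod_{p\nmid ru_0v_0}\Big(1+\frac{p^{w-1}-\kappa(p)}{p-1}\Big).
\end{equation}
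With $\widetilde F(s)=\int_0^\infty F(x)x^{s-1}dx$, and for $u\ne v$, let
$$
\mathcal K_r(u,v;F)=\sum_\pm\ \sums_{\psi\bmod r}\frac{\psi(u_0)\overline\psi(\pm v_0)}{4\pi i}\int_{(\frac12)}\widetilde F(1+w)\frac{\cZ_r(w;u,v)}{\zeta_{uv}(1+w)}\frac{dw}{|u_0\mp v_0|^w}.
$$
The term attached to the characters of conductor $r$ is
$$
\mathcal S_r(h,k)=\sum_{\substack{m,n\\ mh\ne nk}}\mathcal K_r(mh,nk;f_{m,n}).
$$

\begin{theorem}\label{thm3}
There is an absolute constant $c>0$ such that, for fixed $0<\vartheta<4/3$, for $1\le R_0\le Q^{2/3}$, and for arbitrary $\lambda_h\ll h^\epsilon$,
$$
\Delta[\lambda]=\mathcal D[\lambda]+\sum_{r\le R_0}\mathcal S_r[\lambda]+O\big(Q^{2-c(4-3\vartheta)}+Q^{1+\vartheta+\epsilon}R_0^{-1/2}\big).
$$
\end{theorem}

Thus the characters of conductor up to about $(N/Q)^2$ account for the moment, with a power saving. We shall see that under \eqref{hyp} only $r=1$ survives, and that $\mathcal D+\mathcal S_1$ then reduces to $\mathcal M$.

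The main obstacle is that $mh$ in \eqref{afe} can be as large as $QN$. Once $N>Q$ this exceeds $Q^2$, and the asymptotic large sieve of \cite{ALS,CIS} no longer applies. An average over $t$ would suppress these unbalanced terms. Chandee, Li, Matom\"aki and Radziwi{\l}{\l} \cite{CLMR} met such terms in the sixth moment at the central point, where all variables are smooth and bounds for sums of Kloosterman sums are available. Our main new tool is Proposition \ref{prop}, a power saving over the large sieve for bilinear forms weighted by root numbers, with arbitrary coefficients.

For the balanced terms we follow the divisor switching of \cite{CIS}. We set aside all characters of small conductor, as Drappeau \cite{Dr} does in the dispersion method. The calculation in Section 7 is a version of that in \cite[Sections 7 and 8]{CIS}.

The large sieve gives $\Delta[\lambda]\ll Q^{2+\epsilon}$ up to $\vartheta=3/2$, and we do not obtain an asymptotic formula in that whole range. The restriction to $4/3$ in Theorem \ref{thm3} comes from \eqref{Ylen}. We have not tried to optimize the savings, and for $\vartheta$ well below $1$ the error term of \cite{CIS} is smaller than ours.

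\section{Preliminary reductions}

\noindent We write $A\lesssim B$ for $A\ll Q^\epsilon B$, where $\epsilon>0$ is arbitrarily small and may vary. A quantity is \emph{negligible} if it is $O(Q^{-A})$ for every $A$. A function $\omega$ is \emph{smooth at scale} $M$ if it is supported in $[M/4,4M]$ and $x^j\omega^{(j)}(x)\ll_jQ^{j\epsilon}$ for all $j\ge0$. All parameters lie between fixed powers of $Q$. We put
$$
\rho=(4-3\vartheta)/100,\qquad C=Q^{\rho/4}.
$$

Split $m,n$ smoothly, and $h,k$ sharply, into dyadic ranges of sizes $M_1,M_2,H,K$. The ranges with $M_1M_2>Q^{1+\epsilon}$ are negligible in each of $\Delta$, $\mathcal D$ and $\mathcal S_r$. In the others, write $V_{\alpha,\beta}$ as an integral on $\operatorname{Re}s=\epsilon$, truncated at $|s|\le Q^\epsilon$. Then $\Delta[\lambda]$ becomes a superposition, of total mass $\lesssim1$, of \emph{blocks}
$$
\mathcal B=\sum_{u,v}x_u\overline{y_v}\sum_qF(q)\sumf_{\chi\bmod q}\chi(u)\overline\chi(v),
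$$
where
$$
x_u=\frac1{\sqrt u}\sum_{\substack{mh=u\\H<h\le2H}}\omega_1(m)\lambda_h,\qquad y_v=\frac1{\sqrt v}\sum_{\substack{nk=v\\K<k\le2K}}\omega_2(n)\lambda_k.
$$
Here $\omega_1,\omega_2,F$ are smooth at scales $M_1,M_2,Q$, and $F$ is supported in $[Q,2Q]$. The main term of Theorem \ref{thm3} is the same superposition of
$$
\mathcal B^0=(\text{the terms $u=v$ of }\mathcal B)+\sum_{r\le R_0}\sum_{u\ne v}x_u\overline{y_v}\,\mathcal K_r(u,v;F).
$$
Let $X=\max(M_1H,M_2K)$. We call the block \emph{balanced} if $X\le Q^2/C^2$, and \emph{unbalanced} otherwise.

For a primitive character $\psi\bmod r$ put $\cX_d(\psi,t)=\sum_ux_{du}\psi(u)u^{-it}$, and define $\cY_d$ in the same way from $y$. Sorting the terms by $d''=(h,d)$ gives
\begin{equation}\label{fact}
\cX_d(\psi,t)=\frac1{\sqrt d}\sum_{d'd''=d}\Big(\sum_m\frac{\omega_1(d'm)\psi(m)}{m^{\frac12+it}}\Big)\Big(\sum_{\substack{H<d''h\le2H\\(h,d')=1}}\frac{\lambda_{d''h}\psi(h)}{h^{\frac12+it}}\Big).
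\end{equation}
Call the two factors $L(\psi,t)$ and $A(\psi,t)$. Their lengths are $M'=M_1/d'$ and $H'=H/d''$. Let $L^\circ=L$ if $r>1$. If $r=1$, let $L^\circ$ be $L$ minus the corresponding integral over $m$. Replacing $L$ by $L^\circ$ defines $\cX_d^\circ$ and $\cY_d^\circ$. For $R=1,2,4,\dots$ and $T\ge1$ write
$$
\|f\|_{R,T}^2=\sum_{R\le r<2R}\ \sums_{\psi\bmod r}\int_{-T}^T|f(\psi,t)|^2dt.
$$
We use the large sieve in its additive and multiplicative forms, and in Gallagher's hybrid form $\|\sum_{n\le Y}c_n\psi(n)n^{-it}\|_{R,T}^2\ll(R^2T+Y)\sum|c_n|^2$; see \cite[Chapter 7]{IK}.

\begin{lemma}\label{mean}
For $r<2R$ and $|t|\le T$ we have $|L^\circ|^2\lesssim\min(M',RT/M')$. Moreover
\begin{align}
\|LA\|_{R,T}^2+\|L^\circ A\|^2_{R,T}&\lesssim R^2T+M'H',\label{mva}\\
\|L^\circ A\|_{R,T}^2&\lesssim R^2T+H'\sqrt{RT}.\label{mvb}
\end{align}
\end{lemma}

\begin{proof}
Let $\omega(x)=\omega_1(d'x)$. The subtracted integral is $\widetilde\omega(\frac12-it)\lesssim\sqrt{M'}(1+|t|)^{-2}$. So $|L^\circ|^2\lesssim M'$ trivially, and \eqref{mva} follows from the large sieve. For $\sigma<1/2$ we have
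$$
L^\circ(\psi,t)=\frac1{2\pi i}\int_{(\sigma)}\widetilde\omega(s)L(\tfrac12+it+s,\psi)\,ds.
$$
The choice $\sigma=-1/2$ gives $|L^\circ|^2\lesssim RT/M'$. For \eqref{mvb} take $\sigma=0$. By the approximate functional equation \cite[Theorem 5.3]{IK} and Mellin inversion of its weight, the $L$-function is bounded by an average of Dirichlet polynomials of length $\lesssim\sqrt{RT}$ whose coefficients do not depend on $r$ or $t$. Now apply the large sieve.
\end{proof}

Fix a sign, and write
$$
y=|u_0\mp v_0|,\qquad\Psi_r=\sums_{\psi\bmod r}\psi(u_0)\overline\psi(\pm v_0).
$$
Since $\Psi_r=0$ unless $(r,u_0v_0)=1$, we assume this condition when discussing its coefficient. For $B\ge0$, a \emph{kernel of type} $B$ is an expression $\sum_{e|u_0v_0}\mu^2(e)\Phi_{r,g,e}(y)$ in which the smooth functions $\Phi_{r,g,e}$ satisfy
$$
y^j\Phi^{(j)}_{r,g,e}(y)\ll_jQ^{(j+1)\epsilon}\frac{Q^2}{Qre+By}\qquad(j\ge0,\ 0<y\ll X/g).
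$$

\begin{lemma}\label{dual}
Suppose that, for all $d$ and $T$,
$$
\|\cX_d\|_{R,T}^2\lesssim\frac{\nu_1}d\Big(QRT+\frac{BX}d\Big),\qquad\|\cY_d\|_{R,T}^2\lesssim\frac{\nu_2}d\Big(QRT+\frac{BX}d\Big).
$$
Then for any kernel of type $B$,
$$
\sum_{R\le r<2R}\sum_{u\ne v}x_u\overline{y_v}\,\Psi_r\sum_{e|u_0v_0}\mu^2(e)\Phi_{r,g,e}(y)\lesssim Q^2\sqrt{\nu_1\nu_2}+Q.
$$
\end{lemma}

\begin{proof}
Insert a smooth dyadic partition of unity in $y$. For the upper sign the condition $u\ne v$ is now redundant. For the lower sign we drop it at a cost $\lesssim Q$, because $\sum^*_{\psi\bmod r}\psi(-1)\ll1$.

Take the piece $y\asymp Y$ of $\Phi_{r,g,e}$, where $Y\ll X/g$, and put $T=1+X/(gY)$. Multiply it by redundant smooth cutoffs to $u_0\asymp M_1H/g$ and $v_0\asymp M_2K/g$, and regard it as a function of $\log u_0$ and $\log(v_0/u_0)$. These variables range over sets of measure $O(1)$ and $O(1/T)$, and differentiating in them costs $Q^\epsilon$ and $Q^\epsilon T$. By Fourier inversion the piece equals, up to a negligible error,
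$$
\int_{|t_0|\le Q^\epsilon}\int_{|t|\le Q^\epsilon T}\Theta_{r,g,e}(t_0,t)u_0^{-i(t_0+t)}v_0^{it}\,dt\,dt_0,\qquad\Theta_{r,g,e}\lesssim\frac{Q^2}{QRTe+BX/g}.
$$
Write $e=e_1e_2$ with $e_1|u_0$ and $e_2|v_0$. Detect $(u_0,v_0)=1$ by a sum of $\mu(f)$ over $f|(u_0,v_0)$, and put $d_i=[e_i,f]$. Apart from factors of modulus at most $1$, the sum over $u_0,v_0$ is now $\cX_{gd_1}(\psi,t_0+t)\overline{\cY_{gd_2}(\psi,t)}$. Note that $QRT+BX/(gd_i)\le(QRTe+BX/g)/e_i$. Cauchy's inequality therefore bounds the total by
$$
\lesssim Q^2\sqrt{\nu_1\nu_2}\sum_{g,e_1,e_2,f\le Q^{O(1)}}\frac1{g\sqrt{e_1e_2d_1d_2}}\lesssim Q^2\sqrt{\nu_1\nu_2}.\qedhere
$$
\end{proof}

\begin{lemma}\label{kern}
For $B\ge1/2$, the following is a kernel of type $B$:
$$
\frac1{2\pi i}\int_{(\frac12)}\widetilde F(1+w)\cZ_r(w;u,v)\sum_{\substack{c>B\\(c,uv)=1}}\frac{\mu(c)}{c^{1+w}}\,\frac{dw}{y^w}.
$$
In particular the integral in $\mathcal K_r$ is a kernel of type $1$.
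\end{lemma}

\begin{proof}
Let $\epsilon\le\sigma=\operatorname{Re}w\le1-\epsilon$. For $p\nmid r$, the factor at $p$ of $\cZ_r/\zeta(1-w)$ is
$$
1+\frac{p^{w-1}-\kappa(p)}{p-1}-\one_{p|u_0v_0}\frac{p^w-\kappa(p)}{p-1},
$$
and the last fraction is $O(p^{\sigma-1})$. Detect $(c,u_0v_0)=1$ by M\"obius inversion, and use $\sum_{c>B,\,e'|c}c^{-1-\sigma}\ll B^{-\sigma}/e'$. Multiplying out, the product of $\cZ_r$ and the sum over $c$ becomes $\sum_{e|u_0v_0}\mu^2(e)\gamma_{r,g,e}(w)$, with $\gamma_{r,g,e}$ holomorphic and
\begin{equation}\label{gamma}
\gamma_{r,g,e}(w)\ll(1+|w|)(reg)^\epsilon(re)^{\sigma-1}B^{-\sigma}.
\end{equation}
Move the integral to $\sigma=\epsilon$ if $Qre\ge By$, and to $\sigma=1-\epsilon$ otherwise.
\end{proof}

\section{The balanced blocks: passing to the complementary divisor}

\noindent In this section we show that a balanced block satisfies
\begin{equation}\label{bal}
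\mathcal B-\mathcal B^0\lesssim Q^2/C+QNR_0^{-1/2}.
\end{equation}
Two kinds of kernel contribute no more than this.
\begin{enumerate}
\item[(i)] A kernel of type $0$, multiplied by $\min(1,Q/(Cr))$ and summed over $r>R_0$. Here $r>1$, so by \eqref{mvb} Lemma \ref{dual} applies with $\nu_1=\nu_2=R/Q+N/(Q\sqrt R)$.
\item[(ii)] A kernel of type $C$, summed over $r\le R_0$. Since $R_0\le Q/C$, by \eqref{mva} Lemma \ref{dual} applies with $\nu_1=\nu_2=1/C$.
\end{enumerate}

Let $u\ne v$. The sum over even primitive characters is the average over both signs of
$$
\sum_qF(q)\sums_{\chi\bmod q}\chi(u)\overline\chi(\pm v)=\sum_{(cd,uv)=1}\mu(c)F(cd)\sum_{\substack{r|d\\r>R_0}}\Psi_r.
$$
This identity holds because, for fixed $q=cd$, the sum of $\mu(c)$ forces $r=q$. Write the right side as $T_1-T_2+T_3$. Here $T_1$ is the part with $c>C$, while $T_2$ and $T_3$ have $c\le C$, with the condition $r>R_0$ replaced by $r\le R_0$ in $T_2$ and dropped in $T_3$.

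In $T_1$ and $T_2$ put $d=r\ell$, and detect $(c\ell,u_0v_0)=1$ by a sum of $\mu(e)$ over $e|(c\ell,u_0v_0)$. In $T_1$ we have $r\le2Q/C$, and there are $\lesssim Q/(re)$ pairs $c,\ell$. So $T_1$ is of kind (i).

In $T_2$ the variable $\ell$ is subject to $(\ell,g)=1$ and $e|c\ell$. Replace the sum over $\ell$ by the integral times the density of such $\ell$. The error is $\lesssim\min(1,Q(e,c)/(cre))$. Summed over $c\le C$ this is $\lesssim\min(C,Q/(re))$, which is of kind (ii) since $y\ll Q^2/C^2$. What remains of $T_2$ is
\begin{equation}\label{T2}
\widetilde F(1)\frac{\phi(uv)}{uv}\sum_{\substack{c\le C\\(c,uv)=1}}\frac{\mu(c)}c\sum_{\substack{r\le R_0\\(r,g)=1}}\frac{\Psi_r}r.
\end{equation}

In $T_3$ we use $\sum_{r|d}\Psi_r=\phi(d)\one_{d|y}$ and $\phi(d)\one_{(d,g)=1}=d\sum_{a|d}\mu(a)\kappa(a)$. Pass to the complementary divisor $\ell=y/d$. With $F_1(x)=xF(x)$ this gives
$$
T_3=\sum_{\substack{c\le C\\(c,uv)=1}}\frac{\mu(c)}c\sum_{a\ell|y}\mu(a)\kappa(a)F_1\Big(\frac{cy}\ell\Big).
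$$
Add the redundant condition $a\le Q^{10}$ and detect $a\ell|y$ with characters:
$$
T_3=\sum_r\Psi_r\sum_{\substack{c\le C\\(c,uv)=1}}\frac{\mu(c)}c\sum_{\substack{a\le Q^{10},\ r|a\ell\\(a\ell,u_0v_0)=1}}\frac{\mu(a)\kappa(a)}{\phi(a\ell)}F_1\Big(\frac{cy}\ell\Big).
$$
The support of $F$ gives $g\ell\ll CX/Q\le Q/C$. Hence $\kappa(a)\le\min(1,g/a)\ll\min(1,Q/(Cr))$. For $r>R_0$, detect $(ca\ell,u_0v_0)=1$ with a variable $e$ as before. Then $(e,r)=1$, and the sum of $1/(c\phi(a\ell))$ over $re|ca\ell$ is $\lesssim1/(re)$. So these terms are of kind (i).

For $r\le R_0$ we remove the condition $a\le Q^{10}$, at a total cost $O(1)$. Comparing Euler factors, for $\operatorname{Re}w=-1/2$ we have
$$
\sum_{\substack{r|a\ell\\(a\ell,u_0v_0)=1}}\frac{\mu(a)\kappa(a)\ell^w}{\phi(a\ell)}=\sum_{\substack{r|n\\(n,u_0v_0)=1}}\frac{n^w}{\phi(n)}\prod_{p|n}\Big(1-\frac{\kappa(p)}{p^w}\Big)=\cZ_r(w;u,v).
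$$
The sum over $a,\ell$ in $T_3$ is therefore $\frac1{2\pi i}\int_{(-1/2)}\widetilde F(1+w)\cZ_r(w;u,v)(cy)^{-w}dw$. Move the line to $\operatorname{Re}w=1/2$. By \eqref{Zdef} the only pole is at $w=0$, where $\cZ_r$ has residue $-\one_{(r,g)=1}\phi(uv)/(ruv)$. Its contribution is exactly \eqref{T2}, and so it cancels in $T_3-T_2$.

Finally we extend the sum over $c$ to infinity. By Lemma \ref{kern} the added terms are of kind (ii). Averaging over the signs leaves $\sum_{r\le R_0}\mathcal K_r(u,v;F)$, and \eqref{bal} follows.

\section{The unbalanced blocks}

\noindent These are handled by the following estimate, in which $\tau(\chi)$ is the Gauss sum.

\begin{proposition}\label{prop}
There is an absolute constant $c_0>0$ with the following property. Fix $0<\rho\le1/20$, and suppose that $Q^{1-\rho}\le H\le Q^{3/2-3\rho}$ and $Y\le Q^{2-3\rho}$. Let $F$ be smooth at scale $Q$ and supported in $[Q,2Q]$. Then for any complex numbers $a_h$ and $b_n$,
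$$
\sum_qF(q)\sums_{\chi\bmod q}\frac{\tau(\chi)}{\sqrt q}\sum_{H<h\le2H}a_h\chi(h)\sum_{|n|\le Y}b_n\overline\chi(n)\ll Q^{2-c_0\rho}\|a\|_2\|b\|_2.
$$
\end{proposition}

We apply this now and prove it in the next section. By symmetry suppose that $X=M_1H>Q^2/C^2$. Since $M_1\lesssim Q$, we have $H\ge Q^{1-\rho}$. Poisson summation gives, up to a negligible error,
$$
\sum_m\frac{\omega_1(m)\chi(m)}{\sqrt m}=\frac{\tau(\chi)}{\sqrt q}\int_{\xi\asymp M_1/Q}\omega_1(q\xi)\sum_{0<|l|\le Q^{1+\epsilon}/M_1}\overline\chi(l)e(-l\xi)\,\frac{d\xi}{\sqrt\xi}.
$$
For each $\xi$ we absorb $\omega_1(q\xi)$ into $F$. We combine the sums over $l$ and $v$ with the parity factor $\frac12(1+\overline\chi(-1))$. This gives a sequence $b$ with $\|b\|_2^2\lesssim Q/M_1$, whose length is
\begin{equation}\label{Ylen}
Y\lesssim\frac{QM_2K}{M_1}\lesssim\frac{Q^2K}{M_1^2}\le\frac{C^4N^3}{Q^2}=Q^{2-99\rho}.
\end{equation}
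Proposition \ref{prop} gives $\mathcal B\lesssim Q^{2-c_0\rho}$.

Next, $M_2K/X\lesssim QN^2/X^2\le C^4Q^{-1/3}$, so the block has no diagonal terms. By \eqref{mva} and Lemma \ref{kern}, we may apply Lemma \ref{dual} to $\mathcal B^0$ with $B=\nu_1=1$ and $\nu_2=C^4Q^{-1/3}$. Thus $\mathcal B^0\lesssim C^2Q^{11/6}$, and
\begin{equation}\label{unbal}
\mathcal B-\mathcal B^0\lesssim Q^{2-c_0\rho}+Q^2/C.
\end{equation}

\section{Proof of Proposition \ref{prop}}

\noindent Notation introduced in this section is local to it. Assume that $\|a\|_2=\|b\|_2=1$.

We first multiply both variables by a prime, a device familiar from the large sieve arguments of Forti and Viola \cite{FV} and Heath-Brown \cite{HB}. Choose a prime $P\in[Q^{2\rho},2Q^{2\rho}]$ and replace $a_h,b_n$ by $a_{h/P},b_{n/P}$, supported on multiples of $P$. This only deletes the moduli divisible by $P$. Reduced fractions with such denominators are $P/(4Q^2)$-spaced, so by the large sieve the deleted terms are $O(Q^2/P)$. We may therefore assume that
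$$
Q^\rho\le J:=H/Q\le2Q^{1/2-\rho},\qquad Y\le2Q^{2-\rho},
$$
and that $S(\theta)=\sum a_he(h\theta)$ has period $1/P$.

We use parameters $Z=Q^{c_1\rho}$, $E=Z^6$ and $U=Z^{c_2}$. The absolute constant $c_2$ is chosen large, and then the absolute constant $c_1$ is chosen small. We shall prove that the sum is $\lesssim Q^2Z^{-1/2}$.

\subsection{Neighbouring Farey fractions}
Let $G(q,y)$ be a function of $q\in[Q,2Q]$ and of a reduced residue $y\bmod q$, with $\ell^2$ norm $\|G\|$. Put
$$
\Sigma(G)=\sum_nb_n\sum_{q,y}G(q,y)e(n\overline y/q).
$$
The large sieve gives $\Sigma(G)\ll Q\|G\|$. We may therefore discard any $G$ with $\|G\|^2\lesssim Q^2/Z$. The sum in the proposition is $\Sigma(G)$ with
\begin{equation}\label{Gdef}
G(q,y)=\frac{F(q)}{\sqrt q}\sums_{\chi\bmod q}\overline\chi(y)\sum_ha_h\chi(h).
\end{equation}

Fix an even Schwartz function $\varpi\ge\one_{[-1,1]}$ with $\widehat\varpi$ supported in $[-1,1]$. For $D\ge1$ and $0\le\nu,\nu'<D$ with $\nu\nu'\equiv1\bmod D$, define
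\begin{gather}
\mathcal C_{D,\nu}(G)=\sum_{q,q'}G(q,y)\overline{G(q',y')}\,\widehat\varpi\Big(\frac{Q^2D}{Zqq'}\Big),\nonumber\\
y=\frac{q'-\nu q}D,\qquad y'=\frac{\nu'q'-q}D.\label{yy}
\end{gather}
The sum is over those $q,q'$ for which $y$ is an integer prime to $q$. The vectors $(q,y)$ and $(q',y')$ differ by an element of $SL_2(\mathbb Z)$, so $y'$ is then an integer prime to $q'$.

\begin{lemma}\label{farey}
If $\|G\|\lesssim Q$, and $\mathcal C_{D,\nu}(G)\lesssim Q^2/Z^2$ for all $D\le4Z$ and all $\nu$, then $\Sigma(G)\lesssim Q^2Z^{-1/2}$.
\end{lemma}

\begin{proof}
Apply Cauchy's inequality in $n$ with the majorant $\varpi(nZ/Q^2)$, and then Poisson summation:
$$
|\Sigma(G)|^2\le\frac{Q^2}Z\sum_{x/q\in\mathbb Q/\mathbb Z}\ \sum_{x'/q'\in\mathbb Q}G(q,\overline x)\overline{G(q',\overline{x'})}\,\widehat\varpi\Big(\frac{Q^2(xq'-x'q)}{Zqq'}\Big).
$$
Here $D=xq'-x'q$ satisfies $|D|\le4Z$. The terms with $D=0$ give $O(\|G\|^2)$ in the double sum, and those with $D<0$ are conjugate to those with $D>0$.

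Let $D>0$. There is a unique integer $y\equiv\overline x\bmod q$ with $q'=\nu q+Dy$ and $0\le\nu<D$. If $xy-wq=1$, then $x'=\nu x+Dw$. So $x'/q'$ is reduced exactly when $(\nu,D)=1$. In that case write $\nu\nu'-\nu''D=1$. Then $x'(\nu''q+\nu'y)-q'(\nu''x+\nu'w)=1$, so the inverse of $x'\bmod q'$ is $\nu''q+\nu'y=y'$. The terms with given $D,\nu$ thus form $\mathcal C_{D,\nu}(G)$, and there are $O(Z^2)$ such pairs.
\end{proof}

Let $\mathfrak M$ be the set of $\theta$ with $\|r\theta\|\le U/Q$ for some $1\le r\le UJ$. The wider arcs
\begin{equation}\label{arcs}
|\theta-b/r|\le U^2/(rQ),\qquad r\le UJ,\quad(b,r)=1,
\end{equation}
are disjoint. Choose a periodic function $0\le\Omega\le1$, equal to $1$ on $\mathfrak M$ and supported on \eqref{arcs}, with $\Omega^{(j)}\ll_j(H/U)^j$. The Fourier coefficients of $\Omega S$ outside $[H/2,3H]$ are negligible. So up to a negligible error $S=S_1+\Omega S$, where $S_1$ has frequencies in $[H/2,3H]$, has $L^2$ norm $O(1)$, and is negligible on $\mathfrak M$. Since \eqref{Gdef} is linear in $S$, we treat the two parts separately.

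\subsection{The minor arcs}
Here $a_h$ denotes the coefficients of $S_1$. For $k\ge1$ and $V\le2Q$ we claim that
\begin{equation}\label{var}
\sum_{d\le V}\sum_{y\bmod d}\Big|\sum_{h\equiv y\bmod d}a_{kh}\Big|^2\lesssim\Big(V+\frac QU\Big)\sum_h|a_{kh}|^2+Q^{-100}.
\end{equation}
By Parseval the left side is $\lesssim\sum_{r\le V}r^{-1}\sum_{(b,r)=1}|\sum_ha_{kh}e(bh/r)|^2$. The innermost sum is an average of values of $S_1$ at fractions with denominator $rk$, so it is negligible if $rk\le UJ$. The large sieve on dyadic ranges $r>UJ/k$ now gives \eqref{var}.

Let $A_c(d,y)$ be the sum of $a_h$ over $h\equiv y\bmod d$ with $(h,c)=1$. By orthogonality and $\phi(d)=d\sum_{f|d}\mu(f)/f$,
$$
G=\sum_{c,f}\frac{\mu(c)\mu(f)}{cf}G_{c,f},\qquad G_{c,f}(q,y)=\one_{cf|q}F(q)\sqrt q\,A_c(q/c,y).
$$
Removing $(h,c)=1$ by M\"obius inversion and using \eqref{var}, we get $\|G_{c,f}\|^2\lesssim Q^2(1+c/U)$. Each $q$ occurs for $\lesssim1$ pairs $c,f$. So the terms with $cf>Z$ together have squared norm $\lesssim Q^2/Z$. It remains to verify the second hypothesis of Lemma \ref{farey} for each $G_{c,f}$ with $cf\le Z$.

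The formula for $G_{c,f}(q,y)$ makes sense for all integers $y$. In $\mathcal C_{D,\nu}$ we detect $(q,y)=1$ by a sum of $\mu(k)$ over $k|(q,y)=(q',y')$. For given $q$, each class $y\bmod q$ arises from at most two values of $q'$, and symmetrically. So the terms with $k>E$ contribute
$$
\ll\sum_{k>E}\ \sum_{k|q}\ \sum_{\substack{y\bmod q\\k|y}}|G_{c,f}(q,y)|^2.
$$
Now $A_c(q/c,y)$ is a sum of $a_h$ over at most $c$ classes modulo $q$, all divisible by $k'=k/(k,c)$. We apply \eqref{var} with $k'$ and $V=2Q/k'$, and use $\sum_{k'}\sum_h|a_{k'h}|^2\lesssim1$. This bounds the contribution by $\lesssim Q^2Z^3/E$, which is acceptable.

Now fix $k\le E$, and open $A_c(q/c,y)$ and $A_c(q'/c,y')$ with variables $h$ and $h'$. By \eqref{yy} these are parametrized by
$$
cDh=cq'+jq,\qquad cDh'=-cq+j'q',
$$
where $j\equiv-c\nu$ and $j'\equiv c\nu'\bmod D$. The support of $a$ allows us to assume that $cJ/5\le j,j'\le4cDJ$. For fixed $j,j'$, all the arithmetic conditions depend only on $q,q'$ modulo $L=c^2Dfk$. Insert
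$$
a_h\overline{a_{h'}}=\int_0^1\!\!\int_0^1S_1(cD\theta)\overline{S_1(cD\theta')}\,e\big(-q(j\theta+c\theta')-q'(c\theta-j'\theta')\big)\,d\theta\,d\theta'.
$$
The sum over $q,q'$ carries a smooth weight of size $O(Q)$, so it is $O(Q^3)$. By Poisson summation it is negligible unless
\begin{equation}\label{two}
\|L(j\theta+c\theta')\|\le\xi,\qquad\|L(c\theta-j'\theta')\|\le\xi,\qquad\xi=LQ^{\epsilon-1}.
\end{equation}
We may also assume that neither $cD\theta$ nor $cD\theta'$ lies in $\mathfrak M$.

Fix $\theta$. The first condition in \eqref{two} confines $\theta'$ to $O(Lc)$ intervals, on each of which $Lj'\theta'$ varies by less than $1$. The second then confines $\theta'$ to a set of measure $\ll c\xi/j'\ll\xi/J$. Eliminating $\theta'$, we see that this set is empty unless $n=L(jj'+c^2)$ satisfies $\|n\theta\|\le(j'+c)\xi$. With $\theta_0=cD\theta$ we then have
\begin{equation}\label{box}
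1\le n\le Z^AJ^2,\qquad\|n\theta_0\|\le Z^AJ/Q,
\end{equation}
where $A$ is an absolute constant independent of $c_2$.

The lattice $\{(n,n\theta_0-m):m,n\in\mathbb Z\}$ has determinant $1$. Since $\theta_0\notin\mathfrak M$, it has no non-zero point in $[-UJ,UJ]\times[-U/Q,U/Q]$. The points \eqref{box} lie in the dilate of this box by $Z^AJ/U$. By Minkowski's second theorem their number is
$$
\ll1+Z^AJ/U+Z^{2A}J^3/Q\ll Z^{2A}J/U.
$$
Here we used $J\ge U$ and $J^2U\le Q$. Each $n$ comes from $\lesssim1$ pairs $j,j'$.

The same reasoning applies with $\theta$ and $\theta'$ interchanged. Bounding the product of the two values of $S_1$ by the sum of their squared moduli, we find that the terms with $k\le E$ contribute
$$
\lesssim EQ^3\cdot\frac{Z^{O(1)}}{QJ}\cdot\frac{Z^{2A}J}U=\frac{Q^2Z^{O(1)}}U.
$$
This is at most $Q^2/Z^2$ if $c_2$ is large.

\subsection{The major arcs}
Let $s=\Omega S$. For primitive $\chi$, the sum over $h$ in \eqref{Gdef} is now $\tau(\chi)q^{-1}\sum_z\overline\chi(-z)s(z/q)$. Here and below $z$ runs over reduced residues modulo $q$. For $(t,q)=1$, orthogonality gives
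$$
\sums_{\chi\bmod q}\tau(\chi)\overline\chi(t)=\sum_{\substack{cd=q\\(c,d)=1}}\mu^2(c)\phi(d)e(t\overline c/d).
$$
Hence $G=\sum_cG_c$, where $G_c$ is supported on $q=cd$ with $(c,d)=1$, and
$$
G_c(q,y)=\frac{F(q)\mu^2(c)\phi(d)}{q^{3/2}}\sum_zs(z/q)e(-zy\overline c/d).
$$
By Parseval and Cauchy, $\sum_y|G_c(q,y)|^2\ll c^{-1}\sum_z|s(z/q)|^2$. The large sieve gives $\sum_{q,z}|S(z/q)|^2\ll Q^2$, so we may discard $c>Z$.

We may also discard the arcs \eqref{arcs} with $P\nmid r$. Indeed, let $z/q$ run over the fractions in these arcs and $i$ over residues modulo $P$. For $i\ne i'$ we have $\|b/r-b'/r'+(i-i')/P\|\ge1/(Prr')$, which is more than twice the sum of the radii of the two arcs. The points $z/q+i/P$ are therefore $1/(4Q^2)$-spaced. As $S$ has period $1/P$, the sum of $|S(z/q)|^2$ over these fractions is $O(Q^2/P)$.

The remaining $G$ has $\|G\|\lesssim Q$, and we bound its correlations. Each remaining fraction has the form
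$$
\frac zq=\frac br+\frac j{rq},\qquad P|r,\quad0<|j|\le2U^2,\quad bq\equiv-j\bmod r.
$$
Given $q,r,j$, there are at most $(q,r)\le|j|$ choices of $z$, and $jb\bmod r$ depends only on $q\bmod r$. Also $e(-zy\overline c/d)=e(-zy/q)e(yk/c)$, where $k\equiv z\overline d\bmod c$.

In $\mathcal C_{D,\nu}(G)$ fix $c,k,j$ and the corresponding $c',k',j'$. Put $L=cc'D^2|jj'|$ and $L_1=L/D$, and note that $P\nmid L$. Write $q=q_0+Lm$ and $q'=q_0'+Lm'$, and fix the residues $q_0,q_0'$. Altogether we have made one of $U^{O(1)}$ choices. The factors $e(yk/c)$ and $e(y'k'/c')$ are now constant. The indicator of $(q,y)=1$ is a constant times the sum of $\mu(t)$ over $t|(q,q')$ with $(t,D)=1$. By \eqref{yy} the remaining phase is
$$
-\frac{zy}q+\frac{z'y'}{q'}=\frac{\nu z+\nu'z'}D-\Big(\frac{jq'}{Drq}+\frac{j'q}{Dr'q'}\Big)-\Big(\frac{q'b}{Dr}+\frac{qb'}{Dr'}\Big).
$$
Since $r,r'\ge P$, the first bracket has bounded derivatives in $q/Q$ and $q'/Q$. So does the weight $\widehat\varpi$, and we separate the variables in both by a Fourier series at bounded cost. For given $t,r,r'$, the only factor that still links the two sets of variables is
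$$
\mathsf K(m,m')=e\Big(-\frac{L_1m'b}r-\frac{L_1mb'}{r'}\Big).
$$
Here $b,b'$ are units with $b(q_0+Lm)\equiv-j\bmod r$ and $b'(q_0'+Lm')\equiv-j'\bmod r'$. The value does not depend on their choice, since $jj'|L_1$. We put $\mathsf K=0$ if there are no such units.

\begin{lemma}\label{matrix}
As a matrix indexed by $m,m'\bmod[r,r']$, $\mathsf K$ has norm $\ll L^{3/2}P^{-1/4}\sqrt{rr'}$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, $\mathsf K$ is a tensor product of matrices $\mathsf K_p$ of the same shape, with $r,r'$ replaced by their $p$-parts $p^l,p^{l'}$ and the two phases multiplied by units. By symmetry suppose that $l\ge l'$.

The $(m_1,m_2)$ entry of $\mathsf K_p\mathsf K_p^*$ is a sum over $m'\bmod p^l$. Translating $m'$ by $p^{l'}$ shows that it vanishes unless $p^{l-l'}|L_1(b_1-b_2)$. With $q_i=q_0+Lm_i$ we have
$$
q_1q_2(b_1-b_2)\equiv jL(m_1-m_2)\bmod p^l,
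$$
so this requires $p^{l-l'}|L^3(m_1-m_2)$. Each row thus has at most $p^{l'}(L^3,p^l)$ non-zero entries, of modulus at most $p^l$. Hence $\|\mathsf K_p\|^2\le p^{l+l'}(L^3,p^l)$.

For $p=P$ we have $l'\ge1$. Write $m_1-m_2=P^{l-l'}w$, and take $q_0'+Lm'$ as the variable of summation. In modulus, the entry is $P^{l-l'}$ times a Kloosterman sum modulo $P^{l'}$ whose first argument is a unit multiple of $w$. By Weil's bound \cite[Corollary 11.12]{IK} the entry is $\ll P^{l-l'/2}(w,P^{l'})^{1/2}$. Summing over $w\bmod P^{l'}$ gives $\|\mathsf K_P\|^2\ll P^{l+l'/2}\le P^{l+l'-1/2}$.
\end{proof}

We have $[r,r']\le(UJ)^2\le Q$. On the actual ranges of $m,m'$ the norm of $\mathsf K$ is therefore $\ll QL^{3/2}P^{-1/4}(r,r')/\sqrt{rr'}$. Let $s_r^2$ be the sum of $|s(z/q)|^2$ over the arcs with denominator $r$. The sum over $t$ costs only a divisor function, and we obtain
$$
\mathcal C_{D,\nu}(G)\lesssim\frac{U^{O(1)}}{P^{1/4}}\sum_{r,r'}\frac{(r,r')}{\sqrt{rr'}}s_rs_{r'}\le\frac{U^{O(1)}}{P^{1/4}}\sum_d\Big(\sum_n\frac{s_{dn}}{\sqrt n}\Big)^2\lesssim\frac{U^{O(1)}}{P^{1/4}}\sum_rs_r^2.
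$$
Since $\sum s_r^2\ll Q^2$, this is $\ll Q^2/Z^2$ if $c_1$ is small. Lemma \ref{farey} completes the proof of Proposition \ref{prop}. \qed

\section{The characters of small conductor}

\noindent We return to the notation of Section 2. In this section and the next we assume \eqref{hyp}, with $\eta\le1/2$ as we may. Put $\delta=\min(\rho,\eta^2/10)$.

\begin{lemma}\label{small}
For $R\le Q^{2/3}$ and $T\ge1$ we have $\|L^\circ A\|_{R,T}^2\lesssim Q^{-\delta}(QRT+M'H')$.
\end{lemma}

\begin{proof}
Write $A=\sum c_h\psi(h)h^{-1/2-it}$ and $S_\psi(\theta)=\sum c_h\psi(h)e(h\theta)$. The conditions on $h$ in \eqref{fact} can be detected by M\"obius inversion and additive characters. So \eqref{hyp} gives $\sum c_he(h\theta)\lesssim Q^{1-\eta}$. Using Gauss sums we deduce that $\sum^*_{\psi\bmod r}|S_\psi(\theta)|^2\lesssim rQ^{2-2\eta}$.

For smooth compactly supported $\varphi$, Fourier inversion and Cauchy's inequality give
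$$
\Big|\sum_hc_h\psi(h)\varphi(h)\Big|^2\ll I_\psi\int\Big(|\varphi|^2+\frac{H'^2}{T^2}|\varphi'|^2\Big),\qquad I_\psi=\int_{\mathbb R}\frac{|S_\psi(\theta)|^2\,d\theta}{1+(H'\theta/T)^2}.
$$
Take for $\varphi$ a smooth cutoff to $x\asymp H'$, multiplied either by $x^{-1/2-it}$ with $|t|\le T$, or by $\int_{-T}^Tg(t)x^{-1/2-it}dt$ with $\|g\|_2=1$. In both cases the integral involving $\varphi$ is $O(1)$, in the second by Plancherel. So $|A|^2$ and $\int_{-T}^T|A|^2dt$ are both $O(I_\psi)$, whence
\begin{equation}\label{Abd}
|A|^2\lesssim RTQ^{2-2\eta}/H',\qquad\|A\|^2_{R,T}\lesssim R^2TQ^{2-2\eta}/H'.
\end{equation}

The lemma follows from \eqref{mvb} or \eqref{mva} unless
$$
RT\le(H'Q^{\delta-1})^2\qquad\text{and}\qquad RT\le M'H'Q^{\delta-1}.
$$
Assume both. The first implies $R^2T\le H'$, since $H'^3\le Q^{4-100\rho}$. If $M'\le Q^{\eta/2}$, the second and \eqref{Abd} give
$$
\|L^\circ A\|_{R,T}^2\lesssim M'\|A\|_{R,T}^2\lesssim M'^3H'Q^{2\delta-2\eta}\le M'H'Q^{-\delta}.
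$$
Otherwise let $k=\lceil3/\eta\rceil$, so that $M'^k\ge R^2T$. The large sieve gives $\|(L^\circ)^k\|_{R,T}^2\lesssim M'^k$ and $\|A\|_{R,T}^2\lesssim H'$. By Lemma \ref{mean} and \eqref{Abd},
$$
|L^\circ A|^2\lesssim(RT)^2Q^{2-2\eta}/(M'H')\le M'H'Q^{-\eta}.
$$
H\"older's inequality now yields
$$
\|L^\circ A\|_{R,T}^2\le\Big(\sup|L^\circ A|^2\cdot\|(L^\circ)^k\|_{R,T}^2\cdot\|A\|_{R,T}^{2k}\Big)^{\frac1{k+1}}\lesssim M'H'Q^{-\eta/(k+1)},
$$
and $\eta/(k+1)\ge\delta$.
\end{proof}

By \eqref{fact}, the functions $\cX_d^\circ$ and $\cY_d^\circ$ satisfy the hypotheses of Lemma \ref{dual} with $B=1$ and $\nu_1=\nu_2=Q^{-\delta}$. With Lemma \ref{kern} this gives
\begin{equation}\label{nonpr}
\sum_{2\le r\le Q^{2/3}}\mathcal S_r[\lambda]\lesssim Q^{2-\delta}.
\end{equation}

\section{The principal character and the diagonal}

\noindent Up to an error $\lesssim Q$, the proof of Lemma \ref{dual} expresses $\mathcal S_1[\lambda]$ as a superposition of products $\cX_{gd_1}\overline{\cY_{gd_2}}$. Let $M_1,M_2,Y$ run down to $Q^{-A}$, and $g,e,f$ up to $Q^A$, for a large constant $A$. This adds only empty sums. Now replace $\cX,\cY$ by $\cX-\cX^\circ$, $\cY-\cY^\circ$. Each discarded product has one factor with $\nu=Q^{-\delta}$, and the other has $\nu\le1$ by \eqref{mva}. So the error is $\lesssim Q^{2-\delta/2}$.

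The effect is to replace each sum over $m$ with $d|mh$ by $\frac{(d,h)}d\int_0^\infty dm$, and likewise for $n$. By \eqref{gamma} with $\sigma=1/2$, the resulting series is dominated by
$$
Q^{O(1)}\sum g^{-3/2+\epsilon}(e_1e_2)^{-1/2+\epsilon}(d_1d_2)^{-1}.
$$
This series and the integrals over $m,n$ converge absolutely, with tails decaying like a power of the truncation point. For large $A$ we may therefore remove the truncations. Thus
\begin{gather}
\mathcal S_1[\lambda]=\mathcal P[\lambda]+O(Q^{2-\delta/2+\epsilon}),\label{S1}\\
\mathcal P(h,k)=\frac1{4\pi i}\int_{(\frac12)}\zeta(1-w)\prod_pE_p(w)\int_0^\infty\!\!\int_0^\infty\sum_\pm\frac{\widetilde f_{m,n}(1+w)}{|mh\mp nk|^w}\,dm\,dn\,dw.\nonumber
\end{gather}
Here $E_p(w)$ is the mean, over $p$-adic integers $m$ and $n$, of the factor at $p$ of
$$
\frac{g^w\cZ_1(w;u,v)}{\zeta(1-w)\zeta_{uv}(1+w)},\qquad u=mh,\quad v=nk.
$$

\begin{lemma}
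We have $\prod_pE_p(w)=(h,k)^w\mathfrak c(w)$, where
$$
\mathfrak c(w)=\prod_p\Big(1-\frac1p\Big)\Big(1+\one_{p\nmid hk}(1-p^{-w})\sum_{j\ge1}\frac{\phi^*(p^j)}{p^{2j}}\Big).
$$
\end{lemma}

\begin{proof}
Put $t=1/p$ and $\xi=p^{w-1}$, and let $p^i\|u$, $p^j\|v$. The local factor is $p^{w\min(i,j)}$ times $1-\xi$, $b_1$ or $b_0$, according as $i\ne j$, $i=j\ge1$ or $i=j=0$, where
$$
b_1=\frac{1-2t+t\xi}{1-t},\qquad b_0=\frac{(1-t^2/\xi)(1-t-t^2+t\xi)}{1-t}.
$$
Let $p^a\|h$ and $p^{a'}\|k$, with $a\le a'$ by symmetry. If $a=a'\ge1$, the mean is
$$
p^{aw}\sum_{l\ge0}(t\xi)^l\big((1-t)^2b_1+2t(1-t)(1-\xi)\big)=p^{aw}(1-t).
$$
If $a=a'=0$ we must add $(1-t)^2(b_0-b_1)=(1-t)(1-p^{-w})(t-t^2-t^3)$, and $t-t^2-t^3=\sum_{j\ge1}\phi^*(p^j)p^{-2j}$. If $a<a'$, the terms with $i<a'$ give $p^{aw}(1-t)(1-\xi^{a'-a})$. By the first case the others give $t^{a'-a}p^{a'w}(1-t)$, and the total is again $p^{aw}(1-t)$.
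\end{proof}

Consider the first term of $\sym$ in $f_{m,n}$, and open the Mellin transform as an integral over $q$. Put $w=1-\alpha-\beta+2s$, $mh=\sqrt{xz}$ and $nk=\sqrt{x/z}$. Then
\begin{align*}
\int_0^\infty\!\!\int_0^\infty&\frac{V_{\alpha,\beta}(\pi mn/q)}{m^{\frac12+\alpha}n^{\frac12+\beta}}\sum_\pm\frac{dm\,dn}{|mh\mp nk|^w}\\
&=\frac{h^{\alpha-\frac12}k^{\beta-\frac12}}2\int_0^\infty V_{\alpha,\beta}\Big(\frac{\pi x}{qhk}\Big)\frac{dx}{x^{1+s}}\int_{\mathbb R}\frac{|z|^{s-\alpha-\frac12}}{|1-z|^w}\,dz.
\end{align*}
The integral over $x$ is $-s^{-1}\Gamma_{\alpha,\beta}(-s)(qhk/\pi)^{-s}$. The integral over $z$ is a sum of three beta integrals (compare \cite[Proposition 2]{CIS}), and equals
$$
\sqrt\pi\,\frac{\Gamma(\frac{1-w}2)}{\Gamma(\frac w2)}\frac{\Gamma_{-\beta,-\alpha}(s)}{\Gamma_{\alpha,\beta}(-s)}=\frac{\pi^{1-w}\zeta(w)}{\zeta(1-w)}\frac{\Gamma_{-\beta,-\alpha}(s)}{\Gamma_{\alpha,\beta}(-s)}.
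$$
Write $h_0=h/(h,k)$ and $k_0=k/(h,k)$. Add the second term of $\sym$, relabel the two terms, and move the line to $\operatorname{Re}s=-\epsilon$. No pole is crossed, and with $w'=1+\alpha+\beta+2s$ we obtain
$$
\mathcal P(h,k)=-\frac1{2\pi i}\int_{(-\epsilon)}\sym\frac{\Gamma_{\alpha,\beta}(s)\zeta(w')\mathfrak c(w')}{h_0^{\frac12+\beta+s}k_0^{\frac12+\alpha+s}}\int_0^\infty W\Big(\frac qQ\Big)\frac q2\Big(\frac q\pi\Big)^{\frac{\alpha+\beta}2+s}dq\,\frac{ds}s.
$$

On the diagonal $m=k_0\ell$ and $n=h_0\ell$. Hence $\mathcal D(h,k)=\frac1{2\pi i}\int_{(\epsilon)}I(s)\frac{ds}s$, where
$$
I(s)=\sym\frac{\Gamma_{\alpha,\beta}(s)}{h_0^{\frac12+\beta+s}k_0^{\frac12+\alpha+s}}\sum_{(q,hk)=1}W\Big(\frac qQ\Big)\phi^\flat(q)\Big(\frac q\pi\Big)^{\frac{\alpha+\beta}2+s}\zeta_q(w').
$$
We have $\phi^\flat(q)=\frac12\phi^*(q)+O(1)$. For $\operatorname{Re}s=-\epsilon$, the multiplicative function
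$$
q\mapsto\one_{(q,hk)=1}\frac{\phi^*(q)}q\prod_{p|q}(1-p^{-w'})
$$
has mean value $\mathfrak c(w')$. It is the convolution of $1$ with a function $\theta$ satisfying $\sum|\theta(d)|d^{-3\epsilon}\lesssim1$, so its sum up to $x\le2Q$ is $\mathfrak c(w')x+O(Q^{O(\epsilon)})$. By partial summation,
$$
\mathcal P(h,k)=-\frac1{2\pi i}\int_{(-\epsilon)}I(s)\frac{ds}s+O\Big(\frac{Q^{1+O(\epsilon)}}{\sqrt{h_0k_0}}\Big).
$$
Up to this error, $\mathcal D+\mathcal P$ is the sum of the residues of $I(s)/s$ between the two lines. By continuity we may assume that $\alpha+\beta\ne0$. The residue at $0$ is $\mathcal M(h,k)$. At $s=\pm(\alpha+\beta)/2$ the function $I(s)$ has equal residues, so those of $I(s)/s$ cancel. Since $\sum_{h,k\le N}(h,k)/(hk)\lesssim1$, we conclude that
\begin{equation}\label{DP}
\mathcal D[\lambda]+\mathcal P[\lambda]=\mathcal M[\lambda]+O(Q^{1+\epsilon}).
\end{equation}

\section{Proofs of the theorems}

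\noindent Theorem \ref{thm3} follows from \eqref{bal} and \eqref{unbal} on reassembling the blocks. For Theorem \ref{thm1}, take $R_0=Q^{2/3}$ in Theorem \ref{thm3}. The error $Q^{2/3+\vartheta+\epsilon}$ saves a power, and \eqref{nonpr}, \eqref{S1} and \eqref{DP} evaluate the main term.

It remains to prove Theorem \ref{thm2}. Letting $\alpha,\beta\to0$ in the definition of $\mathcal M$, for $\lambda_h=h/N$ we have
\begin{gather*}
\mathcal M[\lambda]=\Gamma(\tfrac14)^2\sum_qW\Big(\frac qQ\Big)\phi^\flat(q)\frac{\phi(q)}q\,\Sigma_q,\\
\Sigma_q=\frac1{N^2}\sum_{\substack{h,k\le N\\(hk,q)=1}}(h,k)\Big(\log\frac Q{h_0k_0}+O(\log\log Q)\Big).
\end{gather*}
Fix $d=(h,k)$ and put $x=N/d$. The number of coprime pairs $h_0,k_0\le x$ prime to $q$ is
$$
\sigma_qx^2+O\big(\min(x^2,\tau(q)x\log2x)\big),\qquad\sigma_q=\frac{\phi(q)^2}{q^2\zeta_q(2)},
$$
where $\tau(q)$ is the divisor function. Also $\sum_{h_0,k_0\le x}\log(x^2/(h_0k_0))\ll x^2$. Since $\log\tau(q)=o(\log Q)$, uniformly in $q$ we get
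$$
\Sigma_q=\sigma_q\sum_{\substack{d\le N\\(d,q)=1}}\frac1d\log\frac{Qd^2}{N^2}+o\big((\log Q)^2\big)=\Big(\sigma_q\frac{\phi(q)}q\vartheta(1-\vartheta)+o(1)\Big)(\log Q)^2.
$$
For $\vartheta>1$ it follows that $-\mathcal M[\lambda]\gg Q^2(\log Q)^2$. On the other hand $\Delta[\lambda]$ is a sum of squares with non-negative weights, so $\Delta[\lambda]\ge0$. This proves Theorem \ref{thm2}.

\begin{thebibliography}{99}

\bibitem{BH} R. C. Baker and G. Harman, \emph{Exponential sums formed with the M\"obius function}, J. London Math. Soc. (2) 43 (1991), 193--198.

\bibitem{BCH} R. Balasubramanian, J. B. Conrey and D. R. Heath-Brown, \emph{Asymptotic mean square of the product of the Riemann zeta-function and a Dirichlet polynomial}, J. Reine Angew. Math. 357 (1985), 161--181.

\bibitem{BCR} S. Bettin, V. Chandee and M. Radziwi{\l}{\l}, \emph{The mean square of the product of the Riemann zeta-function with Dirichlet polynomials}, J. Reine Angew. Math. 729 (2017), 51--79.

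\bibitem{BPRZ} H. M. Bui, K. Pratt, N. Robles and A. Zaharescu, \emph{Breaking the $\frac12$-barrier for the twisted second moment of Dirichlet $L$-functions}, Adv. Math. 370 (2020), 107175.

\bibitem{CLMR} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi{\l}{\l}, \emph{The sixth moment of Dirichlet $L$-functions at the central point}, arXiv:2409.01457.

\bibitem{ALS} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{Asymptotic large sieve}, arXiv:1105.1176.

\bibitem{CIS} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{The mean square of the product of a Dirichlet $L$-function and a Dirichlet polynomial}, Funct. Approx. Comment. Math. 61 (2019), 147--177; arXiv:1808.02879.

\bibitem{CKLT} J. B. Conrey, C.-H. Kwan, Y. Lin and C. L. Turnage-Butterbaugh, \emph{Critical zeros and unconditional mean value theorems for twisted $\mathrm{PGL}(2)$ and $\mathrm{PGL}(3)$ $L$-functions}, arXiv:2607.00282.

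\bibitem{DRZ} A. Dong, N. Robles and D. Zeindler, \emph{Bilinear forms with Kloosterman fractions and applications}, arXiv:2601.00292 (revised version).

\bibitem{Dr} S. Drappeau, \emph{Sums of Kloosterman sums in arithmetic progressions, and the error term in the dispersion method}, Proc. London Math. Soc. (3) 114 (2017), 684--732.

\bibitem{FV} M. Forti and C. Viola, \emph{On the large sieve type estimates for the Dirichlet series operator}, Proc. Sympos. Pure Math. 24 (1973), 31--49.

\bibitem{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995), 235--275.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Mi} S. D. Miller, \emph{Cancellation in additively twisted sums on $\mathrm{GL}(n)$}, Amer. J. Math. 128 (2006), 699--729.

\bibitem{Pa} A. Pascadi, \emph{Sums of Kloosterman fractions and applications}, arXiv:2611.34917.

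\end{thebibliography}

\end{document}
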